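\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}\newcommand{\cB}{\mathcal B}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bP}{\mathbb P}
\newcommand{\Lmin}{L_{\min}}\newcommand{\Lmax}{L_{\max}}
\newcommand{\Zo}{Z^\circ}\newcommand{\Kp}{K^{\mathrm{perf}}}
\DeclareMathOperator{\Alb}{Alb}\DeclareMathOperator{\Pic}{Pic}
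\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\GL}{GL}

\title[Non-uniruled quotients in positive characteristic]{Non-uniruled quotients of varieties with nef anticanonical divisor in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety with $-K_X$ nef over an algebraically closed field of characteristic $p>0$, and let $X\dashrightarrow Y$ be a rational fibration onto a smooth projective variety that is not uniruled. We show that $Y$ has Kodaira dimension zero, and that the fibration is a fibre bundle in codimension one. Nothing is assumed about $p$ or about the general fibre, which may be non-reduced. This settles the positive characteristic case of a theorem of Qi Zhang. Applications include the Hacon--McKernan inequality for such fibrations and, when the general fibre is strongly $F$-regular, the decomposition theorem of Cao and H\"oring.
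\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Questions of Demailly, Peternell and Schneider (e.g., \cite{DPS96}) led to a structure theory for complex projective manifolds $X$ with $-K_X$ nef. The Albanese morphism of $X$ is surjective \cite{Zha96} and locally trivial \cite{Cao19}. Every non-uniruled variety dominated by $X$ has Kodaira dimension zero \cite{Zha05}, and the maximal rationally connected fibration is locally trivial \cite{CH19}. The last three results rest on positivity of direct images, which fails in characteristic $p$ when the general fibre is too singular. Hence most results in characteristic $p$ assume that the general fibre has mild singularities (e.g., \cite{EG19,PZ19,Eji23,Zha26}). This is a real restriction, since general fibres can be non-reduced even when $X$ is smooth and $K_X\equiv0$ \cite[Section 14]{PZ19}. For the Albanese morphism the restriction has been removed: Ejiri and Patakfalvi proved surjectivity \cite{EP23}, and Fan and Zhang proved local triviality \cite{FZ26}. Their arguments use the global $1$-forms or the group structure of the target. In this article we allow arbitrary fibres over arbitrary non-uniruled targets.

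Three features of characteristic zero do not survive, and they dictate the form of our statements. Zhang's theorem is false for purely inseparable finite maps. It is false for log canonical pairs. Finally, the base of the maximal rationally chain connected fibration can be uniruled, so non-uniruledness has to be assumed. Examples are given in Section \ref{sec:questions}.

\subsection{Results: smooth, boundary free versions}

The base field $k$ is algebraically closed of characteristic $p>0$. A dominant rational map $X\dashrightarrow Y$ is a \emph{rational fibration} if $k(Y)$ is algebraically closed in $k(X)$. It need not be separable. An open set is \emph{big} if its complement has codimension at least two.

\begin{thm}\label{thm:smooth}
Let $\psi:X\dashrightarrow Y$ be a dominant rational map of smooth projective varieties, with $-K_X$ nef and $Y$ not uniruled.
\begin{enumerate}
\item If $\psi$ is separable or a rational fibration, then $\kappa(Y)=0$.
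\item If $\psi$ is a rational fibration, then there are a dense open set $Y^\circ\subseteq Y$ and a projective, fppf locally trivial morphism $X^+\to Y^\circ$, such that $X$ and $X^+$ have big open subsets that are isomorphic over $Y$.
\item $\kappa(X,-K_X)\le\dim X-\dim Y$.
\end{enumerate}
\end{thm}

In characteristic zero, (3) was asked by Hacon and McKernan \cite{HM07} and proved by Ejiri and Gongyo \cite{EG19}. If the general fibre is smooth, we obtain the product theorem of \cite{CH19}.

\begin{cor}\label{cor:product}
In Theorem \ref{thm:smooth}, let $\psi$ be a rational fibration with smooth general fibre $F$, and assume that all numerically flat bundles on $X$ are trivial. Then $X\cong F\times Y'$, where $Y'$ is birational to $Y$ and $K_{Y'}\sim0$.
\end{cor}

The condition on bundles holds if Nori's fundamental group scheme of $X$ is trivial \cite{EM11}.

\subsection{Results: full generality}

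Smooth models of the base are not known to exist, and we do not need them. A rational map is \emph{almost holomorphic} if it restricts to a proper morphism between dense open sets.

\begin{notation}\label{not}
Assume the following.
\begin{enumerate}
\item $X$ is a normal projective variety of dimension $n$, and $\Delta\ge0$ is a $\bQ$-divisor such that $N:=-(K_X+\Delta)$ is $\bQ$-Cartier and nef.
\item $\phi:X\dashrightarrow Z$ is an almost holomorphic rational fibration onto a normal, projective, non-uniruled variety of dimension $b>0$, with function field $K$.
\item The generic fibre $(X_\eta,\Delta_\eta)$ is strongly $F$-regular.
\end{enumerate}
By flattening, we replace $Z$ by a birational model over which the graph of $\phi$ is flat. Then $\phi$ restricts to a faithfully flat morphism $\phi:U\to\Zo$ of smooth varieties, where $U\subseteq X$ is big and $\Zo\subseteq Z$ is open. For a divisor $D$ on $\Zo$, we regard $\phi^*D$ as a Weil divisor on $X$. Fix any very ample divisor $A$ on $X$ and set
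\[\deg D:=\phi^*D\cdot A^{n-1}.\]
\end{notation}

Condition (3) concerns the generic fibre and not the geometric generic fibre. So it holds if $(X,\Delta)$ is strongly $F$-regular, for instance if $X$ is smooth and $\Delta=0$. If $X$ is smooth, then $\phi$ is automatically almost holomorphic (Lemma \ref{lem:almost}).

\begin{thm}\label{thm:main}
In the situation of Notation \ref{not}, the following hold.
\begin{enumerate}
\item $\deg K_Z=0$, and $T_{\Zo}$ is strongly semistable with respect to $\deg$.
\item After replacing $\Zo$ by a big open subset, $U$ is a big open subset of a variety $X^+$ that is projective and fppf locally trivial over $\Zo$.
\item If $X$ is smooth, then $\phi^*K_Z\equiv0$. If moreover $(X,\Delta)$ is strongly $F$-regular, then $\phi^*K_Z\sim_\bQ0$.
\item If $i>0$ and $iN$ is Cartier, then $H^0(X,iN)\otimes_kK\to H^0(X_\eta,iN)$ is injective.
\end{enumerate}
\end{thm}

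\begin{thm}\label{thm:CH}
In the situation of Notation \ref{not}, assume that $X$ is smooth and that the geometric generic fibre $(X_{\bar\eta},\Delta_{\bar\eta})$ is strongly $F$-regular.
\begin{enumerate}
\item There is a normal, $\bQ$-factorial, projective birational model $Y$ of $Z$ with $K_Y\equiv0$, such that $\phi$ induces an equidimensional morphism $f:X\to Y$.
\item There is a nef and $f$-ample line bundle $\mathcal M$ on $X$ such that $(f^*f_*\mathcal M^j)^{\vee\vee}$ is a numerically flat vector bundle for every $j\ge0$.
\item If all numerically flat bundles on $X$ are trivial, then $X\cong F\times Y$ over $Y$, where $F$ is a general fibre.
\end{enumerate}
\end{thm}

We do not know whether Theorem \ref{thm:CH} holds for arbitrary fibres (Question \ref{q:wild}).

\subsection{Idea of the proof}

Let $L$ be very ample, let $\cE_m=\phi_*\cO_U(mL)$, and neglect $\Delta$. For $q=p^e$ the trace of the absolute Frobenius of $X$ gives a map
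\begin{equation}\label{eq:idea}
F^e_*\phi_*\cO_U((q-1)N+qmL)\longrightarrow\cE_m .
\end{equation}
It is generically surjective however bad the geometric fibres are. To use it, we need to know that $F^e_*$ does not lower slopes on $Z$. This would follow from generic semi-positivity of $\Omega_Z$, but that fails for non-uniruled varieties in characteristic $p$ (\cite[Example 8.8]{Miy87}, \cite[Section 5.1]{Lan19}).

We prove that the loss of slope nevertheless tends to zero as $e\to\infty$ (Theorem \ref{thm:frob}). If the tangent sheaf has a positive slope, we pass either to a purely inseparable cover or to a purely inseparable quotient. Both moves lower the canonical degree in proportion to that slope, and neither decreases the loss. By bend and break the canonical degree stays non-negative. So we reach varieties on which the slope, and hence the loss, is arbitrarily small.

A self-improving estimate, of the kind used in \cite{Pat14,EP23}, then shows that $\cE_m$ is semistable. Thus the slope inequality given by \eqref{eq:idea} is asymptotically an equality. If $\deg K_Z>0$, this forces \eqref{eq:idea} to be linear over a purely inseparable extension of $K$. That extension then lies in $k(X)$, which is impossible for a rational fibration.

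\subsection{Notation}

Varieties are integral, $F^e$ is the $e$-th iterate of the absolute Frobenius, and $q=p^e$. We fix the divisor $K_X$ and write $N_j:=\lfloor jN\rfloor$. For a Weil divisor $D$ on $X$ we set
\[\cE(D):=\phi_*\cO_U(D),\qquad V(D):=H^0(X_\eta,\cO_{X_\eta}(D)).\]
We freely replace $\Zo$ by a big open subset and $U$ by its preimage. A vector bundle is \emph{numerically flat} if both it and its dual are nef.

\subsection{Organization}

Section \ref{sec:background} collects the tools. Section \ref{sec:semipos} carries out the argument above and proves Theorem \ref{thm:main}(1). The other statements are deduced in Section \ref{sec:applications}. Section \ref{sec:questions} contains examples and questions.

\section{Background}\label{sec:background}

\subsection{Rational fibrations}

\begin{lem}\label{lem:almost}
A dominant rational map from a smooth projective variety $X$ to a non-uniruled projective variety $Z$ is almost holomorphic.
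\end{lem}

\begin{proof}
Let $\Gamma$ be the normalized graph. Through a general point of each component of the exceptional locus of $\Gamma\to X$ there is a contracted rational curve \cite[Proposition 1.43]{Deb01}. These curves are not contracted in $Z$. So the exceptional locus does not dominate $Z$.
\end{proof}

\begin{lem}
In the situation of Notation \ref{not}, $\cE(D)$ is a torsion-free coherent sheaf with generic stalk $V(D)$.
\end{lem}

\begin{proof}
Only coherence needs proof. By flat base change, $\phi^*\cE(D)=p_{1*}p_2^*\cO_U(D)$, where $p_1,p_2$ are the projections of $U\times_{\Zo}U$. Restriction to the $j$-th infinitesimal neighbourhood of the diagonal maps this torsion-free sheaf to a coherent sheaf. The generic fibre of $p_1$ is irreducible and Cohen--Macaulay, and $\dim_KV(D)<\infty$. So the map is injective for $j\gg0$ by Krull's intersection theorem. Coherence descends along the faithfully flat morphism $\phi$.
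\end{proof}

\subsection{Global generation and surjectivity}

Recall Fujita's vanishing theorem: given a coherent sheaf $\cF$ and an ample divisor $L$ on a projective scheme over a field, there is an $m_0$ such that $\cF(mL+P)$ has no higher cohomology for all $m\ge m_0$ and all nef Cartier divisors $P$.

\begin{lem}\label{lem:gen}
In the situation of Notation \ref{not}, every sufficiently high multiple $L$ of a given ample divisor satisfies the following for all $j\ge0$.
\begin{enumerate}
\item $H^0(X,N_j+L)$ spans $V(N_j+L)$ over $K$.
\item $V(mL)\otimes V(N_j+m'L)\to V(N_j+(m+m')L)$ is surjective for $m\ge0$, $m'\ge1$.
\end{enumerate}
The same holds with $N$ replaced by any nef $\bQ$-Cartier divisor.
\end{lem}

\begin{proof}
Each $\cO_X(N_j)$ is the twist of one of finitely many sheaves $\cF$ by a nef line bundle. Note that $X_\eta$ is a closed subscheme of $X\otimes_kK$. For (1), apply Fujita vanishing to the kernels of $\cF\otimes_kK\to\cF|_{X_\eta}$. For (2), Fujita vanishing shows that the sheaves $\cO_{X_\eta}(N_j+m'L)$ are $0$-regular with respect to two fixed very ample multiples $cL_0$ and $(c+1)L_0$ of the given divisor $L_0$. Now apply Mumford's theorem on regular sheaves repeatedly.
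\end{proof}

Let $(W,\Gamma)$ be a normal projective pair over an $F$-finite field, and write $N=-(K_W+\Gamma)$ in this setting too. By duality, strong $F$-regularity of $(W,\Gamma)$ means that for every effective divisor $E$, the trace map $F^g_*\cO_W(N_{p^g-1}-E)\to\cO_W$ is surjective for all sufficiently divisible $g$. The next lemma is a variant of the uniform surjectivity statements of \cite[Section 2]{Pat14}.

\begin{lem}\label{lem:trace}
Let $(W,\Gamma)$ be strongly $F$-regular with $N$ $\bQ$-Cartier. Let $L$ be an ample and $G$ an effective Cartier divisor. For every sufficiently divisible $g$ there is an $m_0$ such that the trace map
\[H^0(W,N_{q-1}+qmL-aG)\longrightarrow H^0(W,mL),\qquad a:=\frac{q-1}{p^g-1},\]
is surjective for all $m\ge m_0$ and all positive multiples $e$ of $g$.
\end{lem}

\begin{proof}
Let $rN$ be Cartier, and choose an effective Cartier divisor $B$ with $-B\le iN\le B$ for $0\le i<r$. Put $J=\lfloor(p^g-1)/r\rfloor rN-B$. This is a Cartier divisor with $N_{p^g-1}-2B\le J\le N_{p^g-1}$. So $F^g_*\cO_W(J-G)\to\cO_W$ is surjective for sufficiently divisible $g$. Let $\mathcal K$ be its kernel.

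Set $D_0=mL$ and $D_{u+1}=p^gD_u+J-G$. Then $D_u-mL$ is a non-negative multiple of $(p^g-1)mL+J-G$, so it is nef for $m\gg0$. By Fujita vanishing there is an $m_0$ such that $H^1(\mathcal K(D_u))=0$ for all $u$ and all $m\ge m_0$. Thus all the maps $H^0(D_{u+1})\to H^0(D_u)$ are surjective. Finally, $D_{e/g}=qmL+a(J-G)\le N_{q-1}+qmL-aG$.
\end{proof}

\subsection{Slopes}

We work in the situation of Notation \ref{not}. The function $\deg$ vanishes on principal divisors and is positive on every prime divisor of $\Zo$.

\begin{defn}
A \emph{$p$-model} is the normal variety $Y$, homeomorphic to $\Zo$, attached to a field $k(Y)$ with $K^{p^a}\subseteq k(Y)\subseteq K^{1/p^a}$ for some $a$. Morphisms of $p$-models are those given by inclusions of fields. We write $Y_e$ for the $p$-model with field $k(Y)^{1/p^e}$, and $Z_e$ for the one with field $K^{1/p^e}$.
\end{defn}

The degree extends uniquely to divisors on all $p$-models so that it is invariant under pullback. The slope of a coherent sheaf $\cE$ on a $p$-model is $\mu(\cE)=\deg c_1(\cE)/\operatorname{rk}\cE$, where \emph{$\cE$ is always taken modulo torsion}. Slopes do not change when we shrink $\Zo$. So we may assume that any finitely many $p$-models are smooth, and that any finitely many torsion-free sheaves are locally free.

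We use two known theorems. First, $\cE\otimes\Kp$ has a Harder--Narasimhan filtration. That is, the pullback of $\cE$ to some $Z_e$ has a filtration whose quotients are strongly semistable with strictly decreasing slopes. We call this the \emph{strong filtration}, and we write $\Lmax(\cE)$ and $\Lmin(\cE)$ for its largest and smallest slope. For a torsion sheaf, $\Lmin=+\infty$ and $\Lmax=-\infty$. Second, tensor products of strongly semistable sheaves are strongly semistable. For ample polarizations these theorems are due to Langer \cite{Lan04} and to Ramanan and Ramanathan \cite{RR84}. For our degree they are contained in \cite[Section 4.3 and Corollary 5.6.2]{CM20}, applied to the perfect field $\Kp$ with the weighted valuations given by the prime divisors of $\Zo$. There are no archimedean places, so the error terms there vanish. See also \cite{JLRa}. The following rules result.

\begin{enumerate}
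\item[(S1)] If $\cE\to\cF$ is generically surjective, then $\Lmin(\cE)\le\Lmin(\cF)$. If it is generically non-zero, then $\Lmin(\cE)\le\Lmax(\cF)$.
\item[(S2)] If $\cE$ has a finite filtration with quotients $\cE^i$, then $\Lmin(\cE)\ge\min_i\Lmin(\cE^i)$.
\item[(S3)] $\Lmin(\cE\otimes\cF)=\Lmin(\cE)+\Lmin(\cF)$ and $\Lmin(\cE^\vee)=-\Lmax(\cE)$.
\item[(S4)] Pullback by a morphism of $p$-models preserves all slopes. Transporting a sheaf from $Y$ to $Y_e$ along the isomorphism of schemes $Y_e\cong Y$ divides them by $q$. Under this isomorphism $Y_e\to Y$ becomes $F^e$, so $F^{e*}$ multiplies slopes by $q$.
\item[(S5)] A generically surjective map between torsion-free strongly semistable sheaves of the same slope is surjective in codimension one.
\end{enumerate}
Rule (S5) holds because every prime divisor has positive degree.

Non-uniruledness enters the slope estimates only through the next lemma.

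\begin{lem}\label{lem:MM}
Every $p$-model $Y$ satisfies $\deg K_Y\ge0$.
\end{lem}

\begin{proof}
Let $C$ be a general complete intersection curve of members of $|A|$. It lies in $U$ and avoids the preimage of any given subset of codimension two in $\Zo$. For $e\gg0$ we get a map $C^{1/q}\to Z_e\to Y$. Its image lies in the smooth locus and passes through a general point, and $K_Y$ has degree $q\deg K_Y$ on $C^{1/q}$. If this were negative, a projective compactification of $Y$ would be uniruled by the theorem of Miyaoka and Mori \cite{MM86}. Since $Y$ dominates a Frobenius twist of $\Zo$, also $Z$ would be uniruled.
\end{proof}

\subsection{Numerically flat bundles}

The following criterion is needed only for Theorem \ref{thm:CH}. Statements of this kind are known (e.g., \cite{EY23}), and we prove the version we use.

\begin{lem}\label{lem:flat}
Let $X$ be smooth and projective of dimension $n$, $A$ very ample, and $\cW$ a reflexive sheaf with $c_1(\cW)\cdot A^{n-1}=0$. Assume that there are integers $e,c>0$, with $c/q$ arbitrarily small, such that $(F^{e*}\cW)(cA)$ is generically globally generated. Then $\cW$ is a numerically flat vector bundle.
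\end{lem}

\begin{proof}
The assumptions imply that $\cW$ is strongly $A$-semistable. By \cite[Theorem 4.1 and Proposition 5.1]{Lan11}, a reflexive sheaf is a numerically flat bundle if and only if it is strongly $A$-semistable and $\mathrm{ch}_1\cdot A^{n-1}=\mathrm{ch}_2\cdot A^{n-2}=0$. So we may assume that $n\ge2$, make $k$ uncountable, and restrict to a very general complete intersection surface. It then suffices to show that $\cW$ is nef when $n=2$.

Let $\rho=\operatorname{rk}\cW$, and let $\xi$ be the tautological class on $\bP=\bP(\cW)$. The base locus of $|q\xi+cA|$ does not dominate $X$. Suppose that $\xi\cdot C<0$ for a curve $C$. A member of $|q\xi+cA|$ of multiplicity $\nu$ along $C$ has a leading Taylor coefficient, which is a non-zero section of $S^\nu\Omega_\bP(q\xi+cA)|_C$. Hence $(q\xi+cA)\cdot C+c_0\nu\ge0$ for a constant $c_0>0$ depending only on $C$. So $\nu\ge\theta q$ for a fixed $0<\theta\le1$, once $c/q$ is small.

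Take a general curve $B\in|A|$, and blow up $\bP(\cW|_B)$ at a point of $C$, with exceptional divisor $E$. The class $\xi+\frac cqA-\theta E$ is nef on the fibres over $B$, since $\theta\le1$. Its $q$-th multiple is represented by effective divisors having no horizontal curve in common. So it is nef, and its top self-intersection $\rho\frac cqA^2-\theta^\rho$ is non-negative. This is absurd for small $c/q$.
\end{proof}

\section{Semi-positivity}\label{sec:semipos}

Throughout this section we are in the situation of Notation \ref{not}.

\subsection{Positive covers}

For a morphism $\tau:Y'\to Y$ of $p$-models, write $\Omega_\tau=\Omega_{Y'/Y}$. The ideal $\mathcal I$ of the diagonal of $Y'\times_YY'$ is nilpotent. For the Frobenius, the filtration in the next proof is the canonical one \cite{Sun08}.

\begin{lem}\label{lem:push}
Assume that $\mathcal I^{c+1}=0$ with $c\ge1$. Let $\cG\ne0$ be torsion-free on $Y'$, and let $\cH$ be the kernel of the surjection $\tau^*\tau_*\cG\to\cG$. Then
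\[\Lmin(\cH)\ge\Lmin(\cG)+\min_{1\le j\le c}j\Lmin(\Omega_\tau),\]
\[\Lmin(\cG)\ge\Lmin(\tau_*\cG)\ge\Lmin(\cG)+c\min\{0,\Lmin(\Omega_\tau)\}.\]
\end{lem}

\begin{proof}
Filter $\tau^*\tau_*\cG=p_{1*}p_2^*\cG$ by the powers of $\mathcal I$. The $j$-th quotient is a quotient of $\Omega_\tau^{\otimes j}\otimes\cG$. Apply (S1)--(S4).
\end{proof}

\begin{defn}
A \emph{positive cover} of a $p$-model $Y$ is a morphism of $p$-models $\tau:Y'\to Y$ of degree greater than one with $\Lmin(\Omega_\tau)>0$.
\end{defn}

\begin{lem}\label{lem:poscover}
A positive cover satisfies $\deg K_{Y'}\le\deg K_Y-\Lmin(\Omega_\tau)$.
\end{lem}

\begin{proof}
We have $\mu(\tau_*\omega_{Y'})=\mu(\tau_*\cO_{Y'})+\deg K_{Y'}$, and by duality $\tau_*\omega_{Y'}\cong(\tau_*\cO_{Y'})^\vee\otimes\omega_Y$. Hence $\deg K_Y-\deg K_{Y'}=2\mu(\tau_*\cO_{Y'})$. Take $\cG=\cO_{Y'}$ in Lemma \ref{lem:push}. Then
\[\mu(\tau_*\cO_{Y'})=\Big(1-\frac1{\deg\tau}\Big)\mu(\cH)\ge\frac12\Lmin(\Omega_\tau).\qedhere\]
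\end{proof}

The link between Frobenius instability, foliations and the canonical degree goes back to \cite{Miy87,Lan15}. The next two lemmas are quantitative forms of arguments in \cite[Section 3]{JLRb}.

\begin{lem}\label{lem:descent}
Let $\cE$ be torsion-free on a $p$-model $Y$, and let $\cG$ be a step of its strong filtration. If $\cG$ is not defined over $k(Y)$, then $Y$ has a positive cover $\tau$ with
\[\Lmin(\Omega_\tau)\ge\Lmin(\cG)-\Lmax(\cE/\cG).\]
\end{lem}

\begin{proof}
The step $\cG$ is a $\Kp$-point of a Grassmannian of the generic stalk of $\cE$. Let $k(Y')$ be the residue field of its image, so that $k(Y')\ne k(Y)$. On a big open set, $\cG$ gives a $Y$-morphism from $Y'$ to the Grassmann bundle of $\cE$. It is a closed immersion on generic fibres. Hence its differential $\cG\otimes(\tau^*\cE/\cG)^\vee\to\Omega_\tau$ is generically surjective. Apply (S1) and (S3).
\end{proof}

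\begin{lem}\label{lem:fol}
Let $\cF\subseteq T_Y$ be a step of the strong filtration, possibly zero. Assume that $\cF$ is defined over $k(Y)$ and that $\Lmin(\cF)\ge0$.
\begin{enumerate}
\item There is a morphism of $p$-models $Y\to Y''$ with $\deg K_{Y''}=\deg K_Y-(p-1)\deg c_1(\cF)$.
\item If $\cF\ne T_Y$ and $\Lmax(T_Y/\cF)<0$, then $Y$ has a positive cover.
\end{enumerate}
\end{lem}

\begin{proof}
The Lie bracket induces a linear map $\cF\otimes\cF\to T_Y/\cF$, which vanishes by (S1) and (S3). Then the $p$-th power induces a linear map $F^*\cF\to T_Y/\cF$, which vanishes by (S1) and (S4). So $\cF$ is a $p$-closed foliation. Let $Y''=Y/\cF$. Then (1) is the canonical bundle formula of \cite[Corollary 3.4]{Eke87}.

For (2), let $Y^p$ be the $p$-model with field $k(Y)^p$. In codimension one there are local coordinates $x_1,\dots,x_b$ on $Y$ such that $x_1^p,\dots,x_s^p,x_{s+1},\dots,x_b$ are coordinates on $Y''$, where $s=\operatorname{rk}\cF$ \cite[Section 2]{Eke87}. So $\Omega_{Y''/Y^p}$ pulls back to the subsheaf $(T_Y/\cF)^\vee\subseteq\Omega_Y$ spanned by $dx_{s+1},\dots,dx_b$. Taking $p$-th roots of $Y''\to Y^p$ gives $\tau:Y''_1\to Y$ with $\Lmin(\Omega_\tau)=-\Lmax(T_Y/\cF)/p>0$.
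\end{proof}

\subsection{Semi-positivity of Frobenius pushforwards}

\begin{thm}\label{thm:frob}
Let $Y$ be a $p$-model and $\varepsilon>0$. For all $e\gg0$, the morphism $\pi_e:Z_e\to Y$ satisfies
\[\Lmin(\pi_{e*}\cG)\ge\Lmin(\cG)-\varepsilon\]
for every torsion-free sheaf $\cG\ne0$ on $Z_e$.
\end{thm}

\begin{proof}
For any $p$-model $Y$, set
\[\lambda(Y):=\limsup_{e\to\infty}\ \sup_\cG\big(\Lmin(\cG)-\Lmin(\pi_{e*}\cG)\big),\qquad t(Y):=\max\{0,\Lmax(T_Y)\}.\]
We have to show that $\lambda(Y)\le0$. Say that $Y'$ is obtained from $Y$ by a \emph{move} if either $Y'\to Y$ is a positive cover or there is a morphism $Y\to Y'$.

\emph{Step 1: $\lambda(Y)\le b\,t(Y)$.} Choose $a$ with $k(Y)\subseteq K^{1/p^a}$, and factor $\pi_e$ as
\[Z_e\to Y_{e-a}\to\dots\to Y_1\to Y.\]
We apply Lemma \ref{lem:push} to each arrow. The first is a copy of the fixed morphism $Z_a\to Y$, with slopes divided by $p^{e-a}$. So it lowers $\Lmin$ by $O(p^{-e})$, uniformly in $\cG$. For $Y_j\to Y_{j-1}$ we may take $c=b(p-1)$. Its sheaf of relative differentials is $\Omega_{Y_j}$, and $\Lmin(\Omega_{Y_j})\ge-t(Y)/p^j$. So these arrows together lower $\Lmin$ by at most $b(p-1)t(Y)\sum_{j\ge1}p^{-j}=b\,t(Y)$.

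\emph{Step 2: a move does not decrease $\lambda$.} By Lemma \ref{lem:push}, pushing forward along a positive cover $Y'\to Y$ does not lower $\Lmin$, and pushing forward along a morphism $Y\to Y'$ does not raise it. In both cases $\lambda(Y)\le\lambda(Y')$.

\emph{Step 3: if $t(Y)>0$, then some move lowers $\deg K_Y$ by at least $t(Y)/b$.} Let $\mu_1>\dots>\mu_s$ be the positive slopes of the strong filtration of $T_Y$, and put $\mu_{s+1}=0$. Since $s\le b$, there is an $i$ with $\mu_i-\mu_{i+1}\ge t(Y)/b$. The $i$-th step $\cF$ has $\Lmin(\cF)=\mu_i$ and $\Lmax(T_Y/\cF)\le\mu_{i+1}$. If $\cF$ is not defined over $k(Y)$, use Lemmas \ref{lem:descent} and \ref{lem:poscover}. If it is, use Lemma \ref{lem:fol}(1) and $\deg c_1(\cF)\ge\mu_i$.

\emph{Step 4: conclusion.} Consider all $Y'$ obtained from $Y$ by finitely many moves. By Lemma \ref{lem:MM}, the numbers $\deg K_{Y'}$ have a finite infimum. Given $\delta>0$, choose $Y'$ with $\deg K_{Y'}$ within $\delta$ of it. Then $t(Y')\le b\delta$ by Step 3. By Steps 2 and 1, $\lambda(Y)\le\lambda(Y')\le b^2\delta$.
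\end{proof}

\subsection{Slopes of direct images}

Fix a very ample divisor $L$ as in Lemma \ref{lem:gen}. Put $\cE_m:=\cE(mL)$ and $\ell_m:=\Lmin(\cE_m)$. By that lemma, (S1) and (S3),
\begin{equation}\label{eq:super}
\ell_m\ge0,\qquad\ell_{m+m'}\ge\ell_m+\ell_{m'},\qquad\Lmin(\cE(N_j+mL))\ge\ell_{m-1}\quad(j\ge0,\ m\ge1).
\end{equation}
Hence $\ell:=\lim\ell_m/m=\sup\ell_m/m$ exists in $[0,\infty]$.

\begin{prop}\label{prop:boot}
The number $\ell$ is finite, and $\ell_m=m\ell$ for $m\gg0$. Moreover, let $i,j\ge0$ be integers with $iN$ Cartier, and let $\cS\to\cE(iN+jL)$ be a non-zero map of torsion-free sheaves on $\Zo$. Then $\Lmin(\cS)\le j\ell$.
\end{prop}

\begin{proof}
Choose $0\ne s\in V(iN+jL)$ in the image of the generic stalk of $\cS$. Apply Lemma \ref{lem:trace} on $X_\eta$, with $G$ the zero divisor of $s$. Take $g$ so large that $\delta:=1/(p^g-1)$ satisfies $\delta(i+j)<1$. Let $m\ge m_0$, $g\mid e$ and $a=\delta(q-1)$. Multiplication followed by the Frobenius trace of $U$ gives a map
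\[F^e_*\Big(\cS^{\otimes a}\otimes\cE\big(N_{q-1-ai}+(qm-aj)L\big)\Big)\longrightarrow F^e_*\cE(N_{q-1}+qmL)\longrightarrow\cE_m .\]
At the generic point, the image of the first arrow contains all sections divisible by $s^a$. So the composite is generically surjective. By Theorem \ref{thm:frob}, (S4) and \eqref{eq:super},
\[\ell_m\ge\frac{a\Lmin(\cS)+\ell_{qm-aj-1}}{q}-o(1)\qquad(e\to\infty).\]
In the limit we get
\begin{equation}\label{eq:boot}
\ell_m\ge\delta\Lmin(\cS)+(m-\delta j)\ell\qquad\text{for }m\gg0.
\end{equation}
For $\cS=\cO$ and $i=j=0$ this reads $\ell_m\ge m\ell$. So $\ell$ is finite and $\ell_m=m\ell$ for $m\gg0$. Substituting this in \eqref{eq:boot} gives $\Lmin(\cS)\le j\ell$.
\end{proof}

\subsection{The canonical class of the base}

\begin{prop}\label{prop:nocover}
The variety $\Zo$ has no positive cover.
\end{prop}

\begin{proof}
Suppose that $\tau:Z'\to\Zo$ is one. Put $\gamma=\Lmin(\Omega_\tau)>0$ and $K'=k(Z')$. Fix $m\gg0$, and let $e$ be sufficiently large and divisible. Regard $\cE(N_{q-1}+qmL)$ as a sheaf on $Z_e$. There it has $\Lmin\ge(qm-1)\ell/q$, by \eqref{eq:super} and Proposition \ref{prop:boot}. Let $\cG$ be its pushforward to $Z'$. By Theorem \ref{thm:frob} we may assume that $\Lmin(\cG)>m\ell-\gamma$. By Lemma \ref{lem:trace}, the trace gives a non-zero map $\theta:\tau_*\cG\to\cE_m$. By Lemma \ref{lem:push}, the kernel $\cH$ of $\tau^*\tau_*\cG\to\cG$ satisfies
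\[\Lmin(\cH)>m\ell .\]

Choose $q'=p^{e'}$ with $K'\subseteq K^{1/q'}$. Pull $\cH$ back to $Z_{e'}$ and regard the result as a sheaf $\cH'$ on $\Zo$. Then $\Lmin(\cH')>q'm\ell$. Consider the composite
\[\cH'\longrightarrow F^{e'*}\tau_*\cG\xrightarrow{\ F^{e'*}\theta\ }F^{e'*}\cE_m\longrightarrow\cE_{q'm},\]
where the last map sends $h\otimes s$ to $hs^{q'}$. By Proposition \ref{prop:boot}, the composite is zero.

Let $x\in K'$, and let $u$ be an element of the generic stalk of $\cG$ with $\theta(u)\ne0$. The element $x\otimes u-1\otimes xu$ lies in the generic stalk of $\cH$. Its image under the composite is
\[x^{q'}\theta(u)^{q'}-\theta(xu)^{q'}=0 .\]
Hence $x=\theta(xu)/\theta(u)$ lies in $k(X)$. Since $K$ is algebraically closed in $k(X)$, we get $K'=K$, a contradiction.
\end{proof}

\begin{cor}\label{cor:ss}
For $m\gg0$, the sheaf $\cE_m$ is strongly semistable of slope $m\ell$. If $i\ge0$ and $iN$ is Cartier, then $\Lmax(\cE(iN))\le0$.
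\end{cor}

\begin{proof}
By Proposition \ref{prop:nocover} and Lemma \ref{lem:descent}, the strong filtration of every torsion-free sheaf on $\Zo$ is defined over $K$. Apply Proposition \ref{prop:boot} with $\cS$ the first step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $\cF$ be the step of the strong filtration of $T_{\Zo}$ that collects the non-negative slopes. As just noted, it is defined over $K$. By Lemma \ref{lem:fol}(2) and Proposition \ref{prop:nocover}, $\cF=T_{\Zo}$. So $\Lmin(T_{\Zo})\ge0$. On the other hand, $\mu(T_{\Zo})\le0$ by Lemma \ref{lem:MM}. Hence all slopes of $T_{\Zo}$ are zero.
\end{proof}

\section{Applications}\label{sec:applications}

We keep Notation \ref{not}. Replacing $L$ by a multiple, we assume that $\cE_m$ is strongly semistable of slope $m\ell$ for all $m\ge1$. Let $\rho=\operatorname{rk}\cE_1$.

\subsection{Local triviality}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
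We may assume that $\cE_1$ is locally free. As $L$ is very ample, $U\to\bP(\cE_1)$ is an immersion. Let $X^+$ be the closure of its image. After shrinking $\Zo$, the morphism $\phi^+:X^+\to\Zo$ is flat. Let $P\to\Zo$ be the frame bundle of $\cE_1$. For $m\gg0$ we get a $\GL_\rho$-equivariant morphism
\[h:P\to\mathrm{Hilb}\subseteq\bP(\Lambda),\qquad\Lambda:=\textstyle\bigwedge^{\rho_m}S^mk^\rho,\quad\rho_m:=\operatorname{rk}\cE_m,\]
where $\mathrm{Hilb}$ is the relevant Hilbert scheme of $\bP^{\rho-1}$. The bundle $h^*\cO(1)$ descends to $\mathcal D:=\det\phi^+_*\cO_{X^+}(m)$. The sheaf $\phi^+_*\cO_{X^+}(m)$ is the image of $S^m\cE_1\to\cE_m$. So $\deg\mathcal D=m\rho_m\ell$ by (S5).

\emph{Claim. If $W'\subseteq\bP(\Lambda)$ is closed and invariant and does not contain $h(P)$, then the image of $h^{-1}(W')$ in $\Zo$ has codimension at least two.}

Let $I\subseteq S^j\Lambda$ be a subrepresentation that cuts out $W'$. The bundles associated with $I$ and with $S^j\Lambda$ both have slope $jm\rho_m\ell$, since their determinants are the corresponding powers of $\det\cE_1$. The second is a quotient of $\cE_1^{\otimes jm\rho_m}$. So it is strongly semistable, and hence so is the first. The evaluation map from the first to $\mathcal D^j$ is non-zero. By (S5) it is surjective in codimension one, which proves the claim.

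Let $W$ be the closure of $h(P)$. If $W$ had no dense orbit, then by Rosenlicht's theorem it would carry a non-constant invariant rational function. This would descend to a non-constant rational function on $\Zo$, whose general level set contradicts the claim. So $W$ has a dense orbit $O$. Applying the claim to $W\setminus O$ and shrinking $\Zo$, we get $h(P)\subseteq O$. Since $P$ is reduced, $h$ factors through the reduced scheme $O$. The orbit map $\GL_\rho\to O$ is faithfully flat. Hence $\phi^+$ is fppf locally trivial, \emph{as a polarized family}.

Its fibres are irreducible, because the geometric generic fibre is. The open set $U$ meets every fibre and is big in the generic one. So $U$ is big in $X^+$.
\end{proof}

\subsection{Kodaira dimension of the base}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
By part (1), $\phi^*K_Z\cdot A^{n-1}=0$ for every ample $A$. If $n\ge2$, differentiating in $A$ gives $(\phi^*K_Z)^2\cdot A^{n-2}=0$. So $\phi^*K_Z\equiv0$ by the Hodge index theorem.

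Now let $(X,\Delta)$ be strongly $F$-regular, and set $G=\operatorname{Aut}^0(X)_{\mathrm{red}}$. We first show that $G$ acts transitively on $\Alb X$, using a device of \cite{FZ26}. Let $B=\Pic^0(X)_{\mathrm{red}}$, which we may assume to be non-zero. Apply the polarized form of part (2) to $X\times B\to B$, with an ample divisor that restricts to $L+\beta$ over $\beta\in B$. We find an $m>0$ such that the pairs $(X,mL+m\beta)$ are isomorphic for general $\beta$. The automorphisms preserving the numerical class of $L$ form an algebraic group, so $G$ has a dense orbit on $mL+B$. That is, the homomorphism $G\to B$, $g\mapsto g^*(mL)-mL$, is surjective. Thus $\dim G/G_{\mathrm{aff}}\ge\dim\Alb X$, where $G_{\mathrm{aff}}$ is the largest smooth connected affine subgroup. By the theorem of Nishi and Matsumura \cite{Mat63}, $G/G_{\mathrm{aff}}\to\Alb X$ has finite kernel. So it is surjective.

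By the rigidity lemma, $G$ permutes the general fibres of $\phi$, and so it acts birationally on $Z$. The line bundle $\mathcal L=\cO_X(\phi^*K_Z)$ depends only on the subfield $K\subseteq k(X)$. Indeed, at a point $\xi$ of codimension one it is generated by a generator of the top differentials of the valuation ring $K\cap\cO_{X,\xi}$. Hence the action of $G$ on differential forms linearizes $\mathcal L$.

A Borel subgroup $G_1\subseteq G_{\mathrm{aff}}$ acts trivially on $K$, since $Z$ is not uniruled. So it acts on a general fibre of $\phi$, and it has a fixed point $x$ there. It acts trivially on $\mathcal L|_x$, because this line is spanned by a form coming from $Z$. Therefore $\mathcal L$ pulls back to the trivial bundle under the orbit map $G/G_1\to X$ of $x$. Some power of $\mathcal L$ is the pullback of a line bundle on $\Alb X$. That line bundle becomes trivial under the projective surjection $G/G_1\to\Alb X$, so it is torsion.
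\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}(1) and (2)]
Let $K$ be the algebraic closure of $k(Y)$ in $k(X)$. It is separable over $k(Y)$. Choose a model $Z$ of $K$ as in Notation \ref{not}, with a morphism $\sigma:Z\to Y$. It is not uniruled, and Lemma \ref{lem:almost} applies. On $\Zo$ we have $K_Z=\sigma^*K_Y+R$, where $R\ge0$ is the ramification divisor. Since $Y$ is smooth and not uniruled, $K_Y$ is pseudo-effective, by \cite{MM86} and the duality between pseudo-effective divisors and movable curves \cite[Theorem 2.22]{FL17}. As $\deg K_Z=0$, we get $R=0$. So $\sigma$ is \'etale on $\Zo$. If $K=k(Y)$, it is an open immersion there, and (2) follows from Theorem \ref{thm:main}(2).

Let $\pi:\Gamma\to X$ and $f:\Gamma\to Y$ be the projections of the normalized graph of $\psi$. Then $\pi_*f^*K_Y=\phi^*K_Z\sim_\bQ0$. So $f^*K_Y\sim_\bQ E$ for a $\pi$-exceptional $\bQ$-divisor $E$, which is pseudo-effective. For every rational $\varepsilon>0$ the divisor $E+\varepsilon\pi^*A$ is big. Hence there is an effective $D_\varepsilon\sim_\bQ\varepsilon A$ with $E+\pi^*D_\varepsilon\ge0$. Intersecting with an ample class on $\Gamma$ shows that the coefficients of $\pi^*D_\varepsilon$ are $O(\varepsilon)$. So $E\ge0$, and $\kappa(Y)=\kappa(\Gamma,E)=0$.
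\end{proof}

\subsection{Anticanonical sections}

\begin{proof}[Proof of Theorems \ref{thm:main}(4) and \ref{thm:smooth}(3)]
We may assume that $H^0(X,iN)\ne0$. Let $\cS$ be the image of $H^0(X,iN)\otimes\cO_{\Zo}\to\cE(iN)$, and assume that it is locally free. By Corollary \ref{cor:ss}, $\deg\det\cS\le0$. So the non-zero Pl\"ucker coordinates of this quotient have no zeros. Their ratios pull back to units on the big open set $U$, and are therefore constant. Thus the kernel is $H_0\otimes\cO_{\Zo}$ for a subspace $H_0\subseteq H^0(X,iN)$. Its elements vanish on $U$, so $H_0=0$. This proves Theorem \ref{thm:main}(4).

In particular $\kappa(X,N)\le\dim X_\eta$. Applying this to the Stein factorization of $\psi$ gives Theorem \ref{thm:smooth}(3).
\end{proof}

\subsection{The case of strongly $F$-regular fibres}

Step 1 below uses Viehweg's fibre product trick with the Frobenius trace, as in \cite{Pat14}, and the normalization of the polarization used in \cite{Cao19,PZ19}.

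\begin{proof}[Proof of Theorem \ref{thm:CH}]
By Theorem \ref{thm:main}(3), $N':=N+\phi^*K_Z$ is nef. We may assume that $L$ satisfies Lemma \ref{lem:gen} for $N'$ as well. Let $H\ge0$ be very ample on $Z$. Choose a divisor $\rho D$ representing $\det\cE_1$, and put $M=L-\phi^*D$.

\emph{Step 1: numerically flat bundles.} Call a rational number $t>0$ \emph{good} if some multiple of $M+t\phi^*H$ has no base point on $X_\eta$. Large numbers are good. We claim that for good $t$ there is an integer $c>0$ such that
\begin{equation}\label{eq:ggg}
\cE(N'_j+mL)\otimes\cO(\lfloor m(tH-D)\rfloor+cH)\ \text{ is generically globally generated}
\end{equation}
for all $j\ge0$ and $m\ge1$. Indeed, for sufficiently divisible $u$, the global sections of $\cE_u(u(tH-D))$ have no base point on $X_\eta$. So $\bigoplus_mV(mL)$ is a finite module over the $K$-algebra that they generate. By Lemma \ref{lem:gen}, it then suffices to choose $c$ such that finitely many sheaves $\cE_{m'}(\lfloor(m'+1)(tH-D)\rfloor+cH)$ are globally generated.

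The trace of the relative Frobenius of $U\to\Zo$ gives maps
\begin{equation}\label{eq:rel}
\cE(N'_{q-1}+qmL)\longrightarrow F^{e*}\cE_m .
\end{equation}
After base change to $\bar\eta$, these are given by the Frobenius trace of $X_{\bar\eta}$. The inclusion $\det\cE_1\to\cE_1^{\otimes\rho}$ defines a non-zero section $s$ of $L^{\boxtimes\rho}$ on $X_{\bar\eta}^\rho$. With the product boundary, this variety is strongly $F$-regular, being a product of such pairs over an algebraically closed field. Apply Lemma \ref{lem:trace} to it, with $G$ the sum of the zero divisor of $s$ and the pullbacks of $\operatorname{Supp}\Delta$. The latter absorb the difference between rounding before and after base change. We get $\delta=1/(p^g-1)$ and $m$, both independent of $t$, such that for $g\mid e$ and $a=\delta(q-1)$ the map
\[(\det\cE_1)^{a}\otimes\cE(N'_{q-1}+(qm-a)L)^{\otimes\rho}\longrightarrow(F^{e*}\cE_m)^{\otimes\rho}\]
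is generically surjective. The target maps to $\cE_{\rho qm}$, and the image has no base point on $X_\eta$. By \eqref{eq:ggg}, if $t$ is good, then so is $(\lceil(qm-a)t\rceil+c)/(qm)$. This number tends to $(1-\delta/m)t$. Hence there are arbitrarily small good numbers.

In the same way, Lemma \ref{lem:trace} shows that \eqref{eq:rel} is generically surjective for $m\gg0$ and sufficiently divisible $e$. Fix a large multiple $m_1$ of $\rho$. Put $\cB_j=\cE_{jm_1}(-jm_1D)$, which has degree zero, and let $\cW_j$ be the reflexive extension of $\phi^*\cB_j$ to $X$. By \eqref{eq:ggg} and \eqref{eq:rel}, the sheaf $(F^{e*}\cB_j)((\lceil qjm_1t\rceil+c)H)$ is generically globally generated for good $t$. So every $\cW_j$ is a numerically flat vector bundle by Lemma \ref{lem:flat}.

\emph{Step 2: a symmetric correspondence.} The maps $S^j\cW_1\to\cW_j$ are generically surjective maps of numerically flat bundles, hence surjective. So
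\[p_1:Q:=\Proj_X\textstyle\bigoplus_j\cW_j\longrightarrow X\]
is flat and projective, $Q$ is integral, and $\cO_Q(1)$ is nef. By (S5) we may assume that $S^{m_1}\cE_1\to\cE_{m_1}$ is surjective. Then $Q|_U=U\times_{\Zo}X^+$, so $Q^\circ:=U\times_{\Zo}U$ is a big open subset of $Q$.

The line bundle $\mathcal A=\cO_Q(1)\otimes p_1^*\cO_X(m_1L)$ is ample. By flat base change and reflexivity, $H^0(Q^\circ,\mathcal A^j)=H^0(X,\cW_j(jm_1L))$. Therefore
\[Q=\Proj\textstyle\bigoplus_jH^0(Q^\circ,\mathcal A^j).\]
On $Q^\circ$, the bundle $\mathcal A$ is given by $m_1(p_1^*L+p_2^*L-p_1^*\phi^*D)$, which is symmetric in the two factors. So the interchange of the factors extends to an automorphism of $Q$. In particular, the second projection extends to a surjective morphism $p_2:Q\to X$. Comparing on $Q^\circ$ and passing to the normalization of $Q$, we get
\[\cO_Q(1)\equiv m_1p_2^*M,\qquad p_1^*\phi^*D\equiv p_2^*\phi^*D.\]
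Hence $M$ is nef, and $p_2^*L$ is $p_1$-ample.

\emph{Step 3: the morphism.} Embed $X$ by $|L|$. The morphism $p_1$ is flat and $(p_1,p_2)$ is finite. So sending $x$ to the Chow form of the $(n-b)$-cycle $p_{2*}[p_1^{-1}(x)]$ defines a morphism $\chi$ from $X$ to a projective space \cite[Chapter 5, \S\S3--4]{MFK}. The image of $(p_1,p_2)$ contains the diagonal, so $x$ lies on its own cycle. Hence all fibres of $\chi$ have dimension at most $n-b$. For general $x$ the cycle is that of the fibre of $\phi$ through $x$, so $\chi$ contracts the general fibres of $\phi$. Therefore the Stein factorization $f:X\to Y$ of $\chi$ is equidimensional, and $k(Y)=K$.

The prime divisors of $Y$ and those of $\Zo$ both correspond to the non-trivial restrictions to $K$ of the valuations of the prime divisors of $X$. So $Y$ and $\Zo$ are isomorphic in codimension one. A Weil divisor on $Y$ pulls back to a Cartier divisor on $X$. Locally on $Y$, it therefore becomes Cartier on a finite cover cut out by $n-b$ general hyperplanes. Taking norms shows that it is $\bQ$-Cartier. Moreover $f^*K_Y=\phi^*K_Z\equiv0$. This proves (1), and (2) holds with $\mathcal M=\cO_X(m_1M)$.

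In the situation of (3), all $\cW_j$ are trivial. Since $H^0(X,\cW_j)=H^0(\Zo,\cB_j)$, the algebra $\bigoplus_j\cB_j$ is constant. So $X^+\cong F\times\Zo$ as a polarized family. Thus the normal varieties $X$ and $F\times Y$ are isomorphic in codimension one over $Y$, by a map that identifies two relatively ample line bundles. Hence they are isomorphic.
\end{proof}

Corollary \ref{cor:product} follows from Lemma \ref{lem:almost} and Theorem \ref{thm:CH}. The canonical bundle of the second factor is trivial because its pullback to $X$ is numerically flat.

\section{Examples and questions}\label{sec:questions}

The following examples use standard constructions. Let $E$ be a supersingular elliptic curve.

\begin{example}\label{ex:insep}
\emph{Theorem \ref{thm:smooth}(1) fails for general inseparable maps.} Let $\partial_1,\partial_2$ be non-zero invariant vector fields along the two factors of $S=E\times E$. They satisfy $\partial_i^p=0$. Let $h$ be a non-constant rational function on the second factor. Then $\partial_2+h^p\partial_1$ has $p$-th power zero. It spans a subbundle $\cF\subseteq T_S$ isomorphic to $\mathrm{pr}_2^*(h^p)^*\cO_{\bP^1}(-1)$. The quotient $\tau:S\to Y=S/\cF$ is a smooth surface without rational curves, and $\tau^*K_Y=-(p-1)c_1(\cF)$. So $\kappa(Y)=1$.
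\end{example}

\begin{example}
\emph{Strong $F$-regularity cannot be weakened to $F$-purity or to log canonicity.} Take $p=2$ in Example \ref{ex:insep}. Then $S$ is a smooth divisor of relative degree two in the $\bP^1$-bundle $X=\bP(\tau_*\cO_S)\to Y$. So $K_X+S$ is the pullback of a divisor $D$ on $Y$, and $\tau^*D\sim K_S\sim0$. Hence $K_X+S\equiv0$, while $\kappa(Y)=1$.
\end{example}

\begin{example}
\emph{The base of the maximal rationally chain connected fibration can be uniruled.} Let $p>2$. The Kummer surface $S$ of $E\times E$ is unirational \cite{Shi77} and has a fixed point free involution $\iota$. Put $X=(S\times E)/(\iota,-1)$, so that $K_X\equiv0$. Rational curves on $X$ lift to the \'etale cover $S\times E$. Hence $X\to E/\pm1=\bP^1$ is the maximal rationally chain connected fibration.
\end{example}

\begin{question}\label{q:wild}
Does Theorem \ref{thm:CH} hold for smooth $X$ and $\Delta=0$ with no assumption on the geometric generic fibre?
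\end{question}

\begin{question}
Does Theorem \ref{thm:main} hold if $(X_\eta,\Delta_\eta)$ is only Kawamata log terminal?
\end{question}

\end{document}
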